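\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,tikz-cd}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gk}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Ric}{Ric}
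\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}

\title{Critical SPDEs on Homogeneous Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Regularity structures, planar or not, apply to subcritical equations. The harmonic map heat flow driven by space-time white noise in two space dimensions is critical. This paper determines its weak coupling limit on homogeneous spaces, for a small coupling constant and under a symmetry assumption that removes the counterterm. The solution stays smooth, and at large scales it follows the harmonic map heat flow of a different metric, obtained by running the Ricci flow. We also find its Gaussian fluctuations and its pointwise statistics. The results extend to non-reversible equations on Lie groups, where the Ricci flow is replaced by an explicit flow of a connection and a covariance.
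\end{abstract}

\section{Introduction}

The stochastic heat equation for maps into a Riemannian manifold $(M,\gamma)$ is
\begin{align}\label{eq:intro}
\partial_tu=\nabla_i\partial_iu+\sqrt2\,\lambda\,\xi ,
\end{align}
where $\xi$ is a white noise tangent to $M$ along $u$. It is the Langevin dynamic of the non-linear sigma model at temperature $\lambda^2$. Rough ordinary differential equations on a homogeneous space were treated in \cite{CEMM}, and Rahm \cite{Rahm} introduced planar regularity structures with the aim of passing to SPDEs. As with any regularity structure \cite{Hairer}, the equation has to be subcritical. For \eqref{eq:intro} this means one space dimension, where a solution theory is given in \cite{BGHZ}. In two space dimensions infinitely many trees have the degree of the noise, and even the deterministic equation can blow up \cite{CDY}. This is also the dimension in which renormalisation is expected to change the geometry of the target. Polyakov \cite{Polyakov} and Friedan \cite{Friedan} predicted that the effective metric depends on the length scale through what is now called the Ricci flow.

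This paper proves a dynamical form of that prediction. We mollify the noise at scale $\eps$, set $\lambda^2=4\pi\beta/\log(1/\eps)$, and show that the following diagram commutes.
\[
\begin{tikzcd}[column sep=huge]
(M,\gamma) \arrow{r}{\text{Ricci flow for time }\beta} \arrow{d} & (M,\gamma_\beta) \arrow{d}\\
\text{Equation \eqref{eq:intro} on }\mathbb T^2 \arrow{r}{\eps\to0} & \text{Harmonic map heat flow}
\end{tikzcd}
\]
The lower arrow is not a strong limit. The solution keeps oscillations of order one at small scales, and these are what changes the metric. We describe them, and we show that the fluctuations of averaged observables solve the Jacobi heat equation of $\gamma_\beta$ with additive white noise. No invariant measure enters the proof. The main result, Theorem \ref{thm:main}, therefore concerns a left-invariant connection and a noise covariance on a Lie group, with no compatibility between the two.

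There are two restrictions. The constant $\beta$ must lie below a threshold, which does not depend on $\eps$ but is not shown to be the singular time of the Ricci flow. The equation must also satisfy Assumption \ref{ass}, which holds for spheres, hyperbolic spaces, compact semisimple groups and many metrics that are not Einstein.

Weak coupling limits are known for several critical equations with values in a vector space. They rest on the Cole--Hopf transform \cite{CSZ}, on a Gaussian invariant measure \cite{CET}, or on linearity \cite{GR}. The closest results are those of Dunlap and Gu \cite{DGu} and Dunlap and Graham \cite{DGr} on $\partial_tu=\Delta u+\lambda\sigma(u)\xi$. They found a diffusion indexed by the scale, and the tree structure that appears in our pointwise statistics. Their equation has no term quadratic in the gradient, which is the term that carries the curvature here. For the sigma model, the Ricci flow was derived at first order of formal perturbation theory in \cite{CDDR}. The recent works \cite{DHY,OAI} on the mass of $O(N)$ models concern equilibrium measures on the lattice. We know of no earlier limit theorem for \eqref{eq:intro} with a curved target in the critical dimension.

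The proof follows the effective equation from scale to scale, an idea brought to SPDEs by Kupiainen \cite{Kupiainen}, see also \cite{Duch}. Each of our steps is a single explicit gauge transformation, in the spirit of a Newton step in KAM theory. As a result, the effective equations depend on the noise with exactly finite range, and classical inequalities for independent sums control them over $\lambda^{-2}$ steps. The one-loop coefficients are evaluated by the covariant background field expansion of the physics literature \cite{Friedan}.

\smallskip

Section \ref{sec:prelim} fixes the equations and recalls some classical estimates. Section \ref{sec:limit} states the main theorem and derives the Ricci flow from it. Section \ref{sec:ren} constructs the effective equations, and Section \ref{sec:flow} computes the flow of their coefficients. Section \ref{sec:proof} returns to the solution and finishes the proof.

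\section{Preliminaries}\label{sec:prelim}

Repeated indices are summed. The index $i$ runs over the two space directions, and $\partial_0=\partial_t$.

\subsection{Equations on Lie groups}

Let $G$ be a Lie group, and let $(e_a)$ be a basis of its Lie algebra $\g$ of left-invariant vector fields. Every left-invariant torsion-free connection is of the form
\[
\nabla_XY=\Lambda_XY:=\tfrac12[X,Y]+Q(X,Y),\qquad X,Y\in\g,
\]
with $Q$ symmetric and bilinear. Let $\xi$ be a $\g$-valued white noise on $\R\times\mathbb T^2$ with covariance $C=C^{ab}e_a\otimes e_b$, possibly degenerate. For $z=(t,x)$ put $|z|=|t|^{1/2}+|x|$ and $\tau z=(\tau^2t,\tau x)$. Let $\varphi\in C_c^\infty(B(0,1))$ be radial in $x$ with integral one, and put $\xi^\eps=\eps^{-4}\varphi(\eps^{-1}\cdot)*\xi$. We study
\begin{align}\label{eq:spde}
\partial_tg=\nabla_i\partial_ig+\lambda\,g\,\xi^\eps,\qquad g(0)=g_0,\qquad \lambda^2=\frac{4\pi\beta}{\log(1/\eps)},
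\end{align}
for a smooth map $g_0:\mathbb T^2\to G$. In terms of the form $A_\mu=g^{-1}\partial_\mu g$, $\mu=0,1,2$, the equation is
\[
A_0-\partial_iA_i-Q(A_i,A_i)=\lambda\xi^\eps .
\]
Replacing $g$ by $ge^v$ replaces $A$ by its gauge transform
\[
A^v_\mu=e^{-\ad v}A_\mu+\frac{1-e^{-\ad v}}{\ad v}\,\partial_\mu v .
\]
This formula makes sense for any triple $A$, also for one that is complex or does not come from a map.

\begin{assumption}\label{ass}
There is a compact group $\Sigma$ of automorphisms of $\g$ that preserves $Q$ and $C$ and fixes no non-zero vector.
\end{assumption}

The assumption is in force throughout, and $\g$ carries a $\Sigma$-invariant norm. A random vector with a $\Sigma$-invariant law then has mean zero, which is why \eqref{eq:spde} needs no counterterm.

\subsection{Equations on homogeneous spaces as a special case}\label{ssec:hom}

Let $M=G/H$ with $H$ compact, let $\pi:G\to M$ be the projection, and let $\g=\mathfrak h\oplus\m$ be an $\Ad H$-invariant splitting. An invariant metric $\gamma$ is an $\Ad H$-invariant inner product on $\m$. Define a symmetric bilinear map $\mathsf U_\gamma$ on $\m$ by $\gamma(\mathsf U_\gamma(X,X),Y)=\gamma([Y,X]_\m,X)$. By Nomizu's formula \cite[Ch.~X]{KN}, the map $\pi$ is affine from $\nabla$ to the Levi-Civita connection exactly when
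\begin{align}\label{eq:affine}
Q(X,X)_\m=[X_{\mathfrak h},X_\m]+\mathsf U_\gamma(X_\m,X_\m).
\end{align}
Let $Q$ be the right side of \eqref{eq:affine}, and let $C=2\gamma^{-1}\in\m\otimes\m$. Then $u=\pi(g)$ solves \eqref{eq:intro}, and $g$ is an orthonormal frame along $u$. The noise is mollified in this frame. When $H$ is trivial, no auxiliary frame is involved.

In this setting we ask that $\Sigma$ contains $\Ad H$ and preserves the splitting and $\gamma$.

\begin{example}
For spheres and hyperbolic spaces of dimension $d$, take $H=O(d)$ and $\Sigma=\Ad H$. For a bi-invariant metric on a compact semisimple group, take $H$ trivial and $\Sigma=\Ad G$. For an arbitrary left-invariant metric on $SU(2)$, let $\Sigma$ be generated by the half-turns around its principal axes.
\end{example}

\subsection{Schauder estimates and averages}

Fix $\alpha=1/2$. All H\"older spaces are parabolic, on $\R^3$ or on $\mathbb H=\{t\ge0\}$. Functions on $\mathbb H$ are extended by zero before they are convolved.

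Let $Z,\nu$ be matrices with $|Z^{-1}\nu-1|\le1/2$, and let $P$ be the fundamental solution of $Z\partial_t-\nu\Delta$. We use two forms of the Schauder estimates \cite{LSU}. First, if $\Gamma$ has compact support in $\mathbb H$ and $\Gamma-P$ is smooth, then convolution with $\Gamma$ maps $C^\alpha$ to $C^{2+\alpha}$ on either domain. On $\mathbb H$ the result vanishes at $t=0$. Second, the Cauchy problem for $Z\partial_t-\nu\Delta$, plus lower order terms with $C^\alpha$ coefficients, is well posed in $C^{2+\alpha}([0,T]\times\mathbb T^2)$.

For an even integer $q$ and a random variable $I$, put
\[
\|I\|_{q}=\max_{p=2,4,\dots,q}p^{-1/2}\|I\|_{L^p}.
\]
A random field has \emph{range} $r$ if its value at $z$ is determined by the white noise in $B(z,r)$.

\begin{lemma}\label{lem:avg}
Let $\zeta$ be a field of mean zero and range $1$. Let $K\ge1$, and let $\phi$ be supported in a ball of radius $K$, with $|\phi|\le K^{-2}$. Then $I=\int\phi\zeta$ satisfies, uniformly in $K$ and in even $p,q$:
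\begin{enumerate}
\item $\|I\|_q\lesssim\sup_z\|\zeta(z)\|_q$.
\item $\|I\|_{L^p}\lesssim\sqrt p\,\sup_z\|\zeta(z)\|_{L^2}+pK^{-1}\sup_z\|\zeta(z)\|_{L^p}$.
\item If $\|\zeta(z)\|_{L^p}\le bp$ for all $p$ and $z$, then $\|I\|_{L^p}\lesssim b(\sqrt p+pK^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the ball into $O(K^4)$ unit cubes, and group these into boundedly many families whose contributions are independent. For (1), symmetrise and compare the moments of order at most $q$ with those of a Gaussian sum. Part (2) follows from Rosenthal's inequality in the form $\|\sum I_j\|_{L^p}\lesssim\sqrt p\,\|\sum I_j\|_{L^2}+p\|\max|I_j|\|_{L^p}$, see \cite{Pinelis}. Part (3) is Bernstein's inequality.
\end{proof}

If $\phi$ depends smoothly on a parameter, the same bounds hold for local H\"older norms in that parameter, by the Sobolev embedding and Minkowski's inequality.

\section{The weak coupling limit}\label{sec:limit}

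Let $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ be the curvature, and put $\mathcal RX=C^{ab}R(X,e_a)e_b$.

\begin{definition}
The \emph{renormalisation flow} $(Q_s,C_s)$ is the solution, started at $(Q,C)$, of
\begin{equation}\label{eq:flow}
\begin{aligned}
\partial_sQ(X,X)&=\tfrac12C^{ab}\big((\nabla_{e_a}R)(e_b,X)X+(\nabla_XR)(e_a,X)e_b\big)\\
&\quad+(\nabla_XC)^{ab}R(e_a,X)e_b,\\
\partial_sC&=\tfrac12C^{ab}\nabla^2_{e_a,e_b}C+\tfrac12(\mathcal RC+C\mathcal R^\top).
\end{aligned}
\end{equation}
\end{definition}

This is a polynomial ODE on the space of $\Sigma$-invariant pairs. For a flat connection, its second line has the form of the decoupling equation of \cite{DGu,DGr}. It will follow from Proposition \ref{prop:flow} that $C_s$ stays non-negative.

Let $B_s$ be the diffusion on $G$ with generator $\frac12C_s^{ab}e_ae_b$, where $s$ \emph{decreases} from $\beta$ to $0$ and $B_\beta=1$. Put $\mathsf Pf(x)=\E f(xB_0)$.

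\begin{theorem}\label{thm:main}
There is $\beta_0>0$, depending only on $\g,\Sigma,Q,C$ and $\varphi$, with the following property. Let $0<\beta\le\beta_0$, and let $\nabla^\beta$ and $R^\beta$ be the connection and curvature given by $Q_\beta$. Let $\bar g$ be a smooth solution on $[0,T]\times\mathbb T^2$ of
\[
\partial_t\bar g=\nabla^\beta_i\partial_i\bar g,\qquad\bar g(0)=g_0 .
\]
Then the following hold as $\eps\to0$.
\begin{enumerate}
\item With probability tending to one, \eqref{eq:spde} has a smooth solution $g^\eps$ on $[0,T]$.
\item For $f\in C_c^\infty(G)$ and $\phi\in C_c^\infty((0,T)\times\mathbb T^2)$,
\[
\int\phi\,f(g^\eps)\to\int\phi\,\mathsf Pf(\bar g)\quad\text{in probability}.
\]
\item For such $f$ and $\phi$ there are deterministic numbers $m_\eps$ with
\[
\frac1\lambda\Big(\int\phi\,f(g^\eps)-m_\eps\Big)\to\int\phi\;d(\mathsf Pf)(J)\quad\text{in law}.
\]
Here $J$ is the Gaussian distributional vector field along $\bar g$ that solves
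\[
\nabla^\beta_tJ=\nabla^\beta_i\nabla^\beta_iJ+R^\beta(J,\partial_i\bar g)\partial_i\bar g+\bar g\,\bar\xi,\qquad J(0)=0,
\]
and $\bar\xi$ is a white noise with covariance $C_\beta$.
\item Let finitely many points $z_j^\eps$ converge to points $z_j\in(0,T]\times\mathbb T^2$, and suppose that $\eps+|z_j^\eps-z_l^\eps|=\eps^{1-a_{jl}+o(1)}$. Then
\[
\big(g^\eps(z_j^\eps)\big)_j\to\big(\bar g(z_j)B^j_0\big)_j\quad\text{in law}.
\]
The $B^j$ are copies of $B$ that branch along a tree: $B^j$ and $B^l$ agree for $s\ge\beta a_{jl}$, and separate branches are driven by independent noises.
\end{enumerate}
\end{theorem}

The proof occupies Sections \ref{sec:ren}--\ref{sec:proof}. We first specialise to Riemannian targets.

\begin{corollary}\label{cor:ricci}
In the setting of Section \ref{ssec:hom}, let $\partial_s\gamma_s=-2\Ric(\gamma_s)$ with $\gamma_0=\gamma$. Then $\bar u=\pi(\bar g)$ solves the harmonic map heat flow into $(M,\gamma_\beta)$. The conclusions of Theorem \ref{thm:main} hold for $u^\eps=\pi(g^\eps)$, with the Jacobi equation of $\gamma_\beta$ along $\bar u$, noise covariance $2\gamma_\beta^{-1}$, and diffusions with generator $\Delta_{\gamma_s}$.
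\end{corollary}

\begin{proof}
The right side of \eqref{eq:flow} is defined on any manifold with a connection. Evaluate it on $M$, for the Levi-Civita connection and $C=2\gamma^{-1}$. Then $\nabla C=0$, so the second line says that $\partial_s\gamma=-2\Ric$. By the contracted Bianchi identity, the first line says that
\[
\gamma\big((\partial_s\nabla)(X,X),Y\big)=(\nabla_Y\Ric)(X,X)-2(\nabla_X\Ric)(X,Y).
\]
This is the variation of the Levi-Civita connection under the Ricci flow.

Now consider the $\Sigma$-invariant pairs $(Q,C)$ for which the $\m\otimes\m$ part of $C$ is $2\gamma^{-1}$ for some metric $\gamma$, and \eqref{eq:affine} holds. They form a submanifold. At such a pair $\pi$ is affine, so $R$, $C$ and their covariant derivatives are $\pi$-related to those on $M$. By the first paragraph, the vector field \eqref{eq:flow} is tangent to the submanifold and projects to the Ricci flow. Hence $\pi$ is affine for every $s$, and maps the heat flow and its linearisation to those on $M$. Finally, $C^{ab}\Lambda_{e_a}e_b$ is $\Sigma$-invariant and so vanishes. The generator of $B$ is thus $\frac12C_s^{ab}\nabla^2_{e_a,e_b}$, which projects to $\Delta_{\gamma_s}$.
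\end{proof}

\begin{example}
On the unit sphere $S^d$, $d\ge2$, we have $\gamma_s=(1-2(d-1)s)\gamma$. For two points at distance $\eps^{1-a}$ with $0\le a<1$, part (4) gives
\[
\E\big[u^\eps(z_1^\eps)\cdot u^\eps(z_2^\eps)\big]\to\big(1-2(d-1)\beta a\big)^{d/(d-1)} .
\]
This is Polyakov's formula \cite{Polyakov}, here out of equilibrium. For a non-round left-invariant metric on $SU(2)$ the Ricci flow also changes the connection, so the limiting PDE differs from the one obtained by switching off the noise.
\end{example}

\begin{example}
Let $G=\mathbb C$ and $Q(X,X)=\bar X^2$, with $C$ isotropic and $\Sigma$ the cube roots of unity. Then \eqref{eq:spde} is a coupled KPZ system. Its connection is curved, so no change of coordinates removes the non-linearity.
\end{example}

\section{Renormalisation}\label{sec:ren}

We rescale so that the mollifier has size one. Until Section \ref{sec:proof}, the white noise lives on $\R^3$. For a $\Sigma$-invariant triple $\theta=(Z,\nu,Q)$, where $Z,\nu$ are endomorphisms of $\g$, put
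\[
\cL_\theta(A)=ZA_0-\nu\,\partial_iA_i-Q(A_i,A_i),\qquad \cL'_Av=\partial_\kappa\cL_\theta(A^{\kappa v})\big|_{\kappa=0}.
\]
Thus $\cL'_0=Z\partial_t-\nu\Delta$. The equation is $\cL_{\theta_0}(A)=W_0$, with $\theta_0=(1,1,Q)$ and $W_0=\lambda\varphi*\xi$. Fix a compact neighbourhood $\mathcal U$ of $\theta_0$ on which $|Z^{-1}\nu-1|\le1/2$.

We shall choose a large power of two $L$, then a small $\delta$, then a small $\eta$. Implied constants may depend on the constants already chosen, but never on $\lambda$ or on the number of steps.

\subsection{Functionals}

Let $\cB_\delta$ be the open ball of radius $\delta$ in the complex Banach space of forms $A$ with $A_0\in C^\alpha$ and $A_i\in C^{1+\alpha}$. Define dilations by
\[
(\sigma_\tau A)(z)=(\tau^2A_0,\tau A_1,\tau A_2)(\tau z).
\]
Then $\|\sigma_\tau A\|\le\tau\|A\|$ for $0<\tau\le1$.

\begin{definition}
A \emph{functional} $W$ is a random holomorphic map from $\cB_\delta$ to $\g_{\mathbb C}$-valued $C^\alpha_{\rm loc}$ functions, real on real forms, and given both on $\R^3$ and on $\mathbb H$. We require:
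\begin{enumerate}
\item $W(A)(z)$ is determined by $A$ and the noise in $B(z,1)$, and the two versions agree for $t\ge1$.
\item $W$ commutes with the simultaneous action, on $A$ and on the noise, of $\Sigma$, of the isometries of $\R^2$ and, on $\R^3$, of time translations.
\end{enumerate}
We write $|W|_z=\sup_{A\in\cB_\delta}\|W(A)\|_{C^\alpha(B(z,1))}$ and $\|W\|_q=\sup_z\big\||W|_z\big\|_q$.
\end{definition}

Our functionals are built from finitely many convolutions, derivatives and pointwise analytic operations. The supremum may therefore be taken over a countable set of smooth forms, and is measurable. Multiplying $A-A'$ by a cutoff and using Cauchy's estimate gives
\begin{align}\label{eq:cauchy}
\|W(A)-W(A')\|_{C^\alpha(B(z,1))}\lesssim\delta^{-1}|W|_z\,\|A-A'\|_{B(z,3)},\qquad A,A'\in\cB_{\delta/2}.
\end{align}

Give $A_i$ weight one, and $A_0$ and $\partial_jA_i$ weight two. Call $A$ \emph{affine} if $A_0$ is constant and each $A_i$ is an affine function of $x$. For affine $A$, expand $\E W(\sigma_\tau A)(z)$ in $\tau$. The constant term vanishes by Assumption \ref{ass}, and the linear term vanishes by the spatial reflection through $z$. This holds on both domains. On $\R^3$, invariance under translations and under $O(2)$ gives
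\begin{align}\label{eq:loc}
\E W(\sigma_\tau A)(z)=\tau^2\cL_{\theta}(A)(0)+O(\tau^3)
\end{align}
for a unique $\Sigma$-invariant $\theta$, and $|\theta|\lesssim\|W\|_2$. We write $\Loc W=\cL_\theta$, and call $W$ \emph{centred} if $\Loc W=0$. The leading term in \eqref{eq:loc} does not depend on $z$. Hence a functional $v$ with values in $C^{2+\alpha}$ satisfies
\begin{align}\label{eq:locnull}
\Loc\big(A\mapsto\cL'_Av(A)\big)=0 .
\end{align}

\subsection{The renormalisation step}

Define the change of scale by
\[
(\cD W)(A)(z)=L^2\,W(\sigma_{1/L}A)(Lz),\qquad A\in\cB_{L\delta}.
\]
It fixes each $\cL_\theta$ and commutes with $\Loc$.

For $\theta\in\mathcal U$, cut off the fundamental solution $P$ of $\cL'_0$ and subtract a matrix multiple of a bump function. We obtain a kernel $\Gamma$ that is radial in $x$, supported in $B(0,1/4)\cap\mathbb H$, smooth in $\theta$, and satisfies
\[
\int\Gamma=0,\qquad\cL'_0(\Gamma*f)=f-\rho*f,\qquad\rho\in C_c^\infty,\qquad\int\rho=1 .
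\]
Given $W$, put $v=\Gamma*\cD W(A)$ and define
\begin{align}
\cS W(A)&=\cD W(A)-\cL'_Av=\rho*\cD W(A)-(\cL'_A-\cL'_0)v,\label{eq:S}\\
\cN(W)(A)&=\cD W(A^v)-\cD W(A)-\big(\cL_\theta(A^v)-\cL_\theta(A)-\cL'_Av\big).\nonumber
\end{align}
These are the linear and the non-linear part of one gauge transformation:
\begin{align}\label{eq:step}
(\cL_\theta-\cD W)(A^v)=\cL_\theta(A)-\cS W(A)-\cN(W)(A).
\end{align}

If $\sup_z|W|_z$ is small, the Schauder estimate gives $A^v\in\cB_{2\delta}$ for $A\in\cB_\delta$. On such $W$ the map $\cN$ is well defined and holomorphic, and it vanishes to second order at $W=0$. Denote its quadratic and cubic Taylor terms by $\cN_2$ and $\cN_3$. All these maps are Lipschitz in $\theta$. They are also local, so each of them, and each Taylor remainder, is bounded at $z$ by the appropriate power of $\sup_{B(Lz,3L)}|W|_\cdot$. Since $\int\Gamma=0$, we have on $\R^3$
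\begin{align}\label{eq:shift}
\cS c=L^2c,\qquad\cN(W+c)=\cN(W)\qquad\text{for constants }c\in\g .
\end{align}

For a sequence $\theta_j\in\mathcal U$, write $\cS_{m,n}=\cS_{\theta_{n-1}}\cdots\cS_{\theta_m}$.

\begin{lemma}\label{lem:lin}
Let $L$ be large and then $\delta$ small. For every centred $W$, uniformly in $m<n$ and even $q$:
\begin{enumerate}
\item $\cS_{m,n}W$ is centred. Its value at $A=0$ is
\[
S_{m,n}W(0):=\rho_{m,n}*\cD^{n-m}W(0),
\]
where the $\rho_{m,n}$ have integral one and are bounded in $C_c^\infty(B(0,1/2))$.
\item If $W(0)=0$, then $\|\cS_{m,n}W\|_q\le2^{m-n}\|W\|_q$.
\item $\|\cS_{m,n}W\|_q\lesssim\|W\|_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first claim follows from \eqref{eq:locnull}. The Fourier transform of $\rho_{m,n}$ is a product of factors $\hat\rho(L^{-j}\omega)$, $0\le j<n-m$. We have $|\hat\rho(\omega)|\le1+O(|\omega|)$, and $|\hat\rho(\omega)|\le1$ for large $|\omega|$. So every subproduct is bounded by a constant, and the factor with $j=0$ gives rapid decay.

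(2) It is enough to treat one step. The last term of \eqref{eq:S} has norm $O_L(\delta)\|W\|_q$. We show that $\rho*\cD W$ has norm $O(L^{-\alpha})\|W\|_q$, with a constant independent of $L$ and $\delta$.

Near $Lz$, the form $\sigma_{1/L}A$ differs by $O(\delta L^{-2-\alpha})$ from the dilation of the affine Taylor approximation of $A$ at $z$. By \eqref{eq:cauchy} and Taylor expansion in the dilation parameter,
\[
\cD W(A)(z)=\sum_{\mathfrak p}L^{2-|\mathfrak p|}\,W_{\mathfrak p}(Lz)\,\mathfrak p(A/\delta)(z)+O(L^{-\alpha}|W|_{Lz}).
\]
Here $\mathfrak p$ runs over the monomials of weight $|\mathfrak p|\in\{1,2\}$, and $|W_{\mathfrak p}(y)|\lesssim|W|_y$. The remainder has the required size, by Minkowski's inequality. The mean of $W_{\mathfrak p}(Lz)$ vanishes unless $|\mathfrak p|=2$, the domain is $\mathbb H$ and $t\le L^{-2}$. Its convolution with $\rho$ is therefore $O(L^{-2})\|W\|_q$.

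It remains to integrate $(W_{\mathfrak p}-\E W_{\mathfrak p})(L\,\cdot)$ against products $\psi$ of $\mathfrak p(A/\delta)$ with a derivative of a translate of $\rho$. These are bounded in $C^s$, where $s=2+\alpha-|\mathfrak p|<2$. For dyadic $b\in[L^{-1},1]$, let $\psi_b$ be the Taylor polynomial of $\psi$ on each parabolic dyadic box of size $b$. It is constant or affine in $x$ on each box, and $\psi-\psi_b=O(b^s)$. Uniformly in $A$, the integral against $\psi_b-\psi_{2b}$ is bounded by $b^s$ times an average, over boxes, of the absolute values of normalised box integrals against $1$ and the rescaled coordinates. By Lemma \ref{lem:avg}(1), each of these has norm $O((bL)^{-2})\|W\|_q$. The same applies to $\psi_1$. The total is at most a constant times
\[
L^{2-|\mathfrak p|}\Big(\sum_b b^s(bL)^{-2}+L^{-s}\Big)\|W\|_q\lesssim L^{-\alpha}\|W\|_q .
\]

(3) The values $S_{m,n}W(0)$ are bounded by (1) and Lemma \ref{lem:avg}(1). By (2), the norms $d_n$ of $\cS_{m,n}W-S_{m,n}W(0)$ satisfy $d_{n+1}\le d_n/2+O(\|W\|_q)$.
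\end{proof}

We now iterate. Given $\theta_n\in\mathcal U$ and a centred $W_n$, let $\chi_n$ be the indicator of $\{z\in\R^3:|W_n|_z\le\eta\}$, convolved with a smooth probability density that is radial in $x$ and supported in $B(0,1/4)$. Then $|\chi_nW_n|_z\lesssim\eta$ everywhere. Using the operators that belong to $\theta_n$, set
\begin{equation}\label{eq:iteration}
\begin{gathered}
\cL_{\theta_{n+1}}=\cL_{\theta_n}-\Loc\cN(\chi_nW_n),\qquad W_{n+1}=\cS W_n+U_n,\\
U_n=\cN(\chi_nW_n)-\Loc\cN(\chi_nW_n),\qquad v_n=\Gamma*\cD(\chi_nW_n).
\end{gathered}
\end{equation}
The product $\chi_nW_n$ has range $3$, so $W_{n+1}$ has range $6/L+1/4\le1$. Thus $W_{n+1}$ is again a centred functional. By \eqref{eq:step},
\begin{align}\label{eq:exact}
(\cL_{\theta_{n+1}}-W_{n+1})(A)=\cD(\cL_{\theta_n}-W_n)\big(A^{v_n(A)}\big)
\end{align}
at every $z$ such that $\chi_n=1$ on $B(Lz,3L)$. We say that $W_n$ lives at \emph{scale} $n$, and we call $\xi_n=W_n(0)$ the effective noise.

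\subsection{Uniform bounds}

For jointly stationary fields of finite range, put
\[
\gk{\zeta,\zeta'}=\int_{\R^3}\operatorname{Cov}\big(\zeta(0),\zeta'(z)\big)\,dz\in\g\otimes\g .
\]
This form is positive semi-definite and vanishes on derivatives. It does not change if one argument is translated, or convolved with a kernel of integral one. It is also invariant when $\cD$ is applied to both arguments, and we use $\cD$ tacitly to pair fields at different scales. We write $\zeta\equiv\zeta'$ if the difference is null. By the Cauchy--Schwarz inequality, $|\gk{\zeta,\zeta'}|\lesssim\|\zeta\|_2\|\zeta'\|_2$ if each field has range $1$ at its own scale. Note that
\[
\xi_{n+1}\equiv\xi_n+U_n(0),\qquad\text{and put}\qquad\cC_n=\gk{\xi_n,\xi_n}.
\]
Then $\cC_0=\lambda^2C$. Let $k=\lceil\log^2\lambda\rceil$, so that $2^{-k}$ is smaller than any power of $\lambda$. Let $q_*$ be the least even integer above $\lambda^{-2}$.

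\begin{proposition}\label{prop:bound}
There is a constant $\mathsf a$ such that the following holds for small $\eta$ and then small $\lambda$. If
\begin{align}\label{eq:hyp}
\theta_j\in\mathcal U\quad\text{and}\quad|\cC_j|\le(|C|+1)\lambda^2
\end{align}
for all $j<n$, then $\|W_n\|_{q_*}\le\mathsf a\lambda$.
\end{proposition}

\begin{proof}
The case $n=0$ is a Gaussian estimate. Suppose that the bound holds before step $n$. In this proof, implied constants do not depend on $\mathsf a\ge1$ or on $\eta$.

For $j<n$ we have $\|\min(|W_j|_z,\eta)\|_{L^p}\lesssim\mathsf a\lambda\sqrt p$ for all $p$, the case $p\ge q_*$ being trivial. Since $\cN$ is quadratically small,
\[
\big\||U_j|_z\big\|_{L^p}\lesssim\mathsf a^2\lambda^2p,\qquad|U_j|_z\lesssim\eta^2,\qquad\|U_j\|_{q_*}\lesssim\eta\mathsf a\lambda .
\]
Let $m=\max(n-k,0)$, and write
\begin{align}\label{eq:unroll}
\xi_n=S_{m,n}\xi_m+\sum_{j=m}^{n-1}S_{j+1,n}U_j(0).
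\end{align}
Put $K_j=L^{n-j-1}$. By Lemma \ref{lem:avg}(3) and the deterministic bound on $U_j$, the $j$-th summand has $L^p$ norm at most a constant times
\[
\mathsf a^2\lambda^2\sqrt p+\min\big(\mathsf a^2\lambda^2pK_j^{-2},\ \eta^2K_j^2\big).
\]
The minima add up to $O(\eta\mathsf a\lambda\sqrt p)$. So the sum in \eqref{eq:unroll} is $O(k\mathsf a^2\lambda^2+\eta\mathsf a\lambda)$ in $\|\cdot\|_{q_*}$, and it is $O(k\mathsf a^2\lambda^2)$ in $L^2$.

If $m=0$, the first term of \eqref{eq:unroll} is $O(\lambda)$ by Lemma \ref{lem:lin}(3). If $m>0$, the covariance of $\cD^k\xi_m$ has range $2L^{-k}$, and its integral is $\cC_m$ outside the layer $t\lesssim L^{-2k}$. Since $\rho_{m,n}$ is smooth, the variance of the first term at any point is $O(|\cC_m|+L^{-k}\mathsf a^2\lambda^2)$. Hence $\|\xi_n(z)\|_{L^2}\lesssim\lambda$ for small $\lambda$, and the same holds at all earlier steps. Lemma \ref{lem:avg}(2) now gives
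\[
\|S_{m,n}\xi_m\|_{q_*}\lesssim\lambda+q_*L^{-k}\mathsf a\lambda\lesssim\lambda .
\]
We conclude that $\|\xi_j\|_{q_*}\lesssim(1+\eta\mathsf a)\lambda$ for all $j\le n$. By Lemma \ref{lem:lin}(2),
\[
\|W_{j+1}-\xi_{j+1}\|_{q_*}\le\tfrac12\|W_j-\xi_j\|_{q_*}+O\big(\|\xi_j\|_{q_*}+\|U_j\|_{q_*}\big).
\]
Thus $\|W_n\|_{q_*}\le c'(1+\eta\mathsf a)\lambda$, with $c'$ independent of $\mathsf a$ and $\eta$. Take $\mathsf a=2c'$ and $\eta\le1/\mathsf a$.
\end{proof}

From now on, $O(\cdot)$ for random quantities refers to each fixed norm $\|\cdot\|_q$, and $\tilde O(\cdot)$ allows an extra power of $k$. Under \eqref{eq:hyp} we have $W_n=O(\lambda)$, and therefore
\begin{equation}\label{eq:taylor}
\begin{gathered}
\cN(\chi_nW_n)=\cN_2(W_n)+\cN_3(W_n)+O(\lambda^4),\\
U_n=O(\lambda^2),\qquad\theta_{n+1}-\theta_n=O(\lambda^2),\qquad\cC_{n+1}-\cC_n=O(\lambda^3).
\end{gathered}
\end{equation}

\section{The flow of the coefficients}\label{sec:flow}

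We need about $\lambda^{-2}$ steps, so the last bound in \eqref{eq:taylor} is too weak. We improve it on blocks of $\ell=k^5$ steps. In this section we work on $\R^3$. Until Proposition \ref{prop:flow}, we assume \eqref{eq:hyp} up to the last scale that appears.

\subsection{Decorrelation of scales}

The first lemma is an approximate Gaussian integration by parts, proved as in Stein's method. Given a deterministic function $\Phi$ of a functional near the origin, we denote by $\Phi(W)$ the stationary field obtained by translation.

\begin{lemma}\label{lem:stein}
Let $W$ and $\zeta'$ be centred functionals at scale $m$, both $O(1)$, with $\zeta'$ independent of $A$. Let $r\ge1$. Let $\Phi$ be a polynomial of degree at most three in the restriction of a functional to $B(0,r)$, with coefficients of norm at most $r$. If $\Phi$ is unchanged by adding constants to its argument, then
\[
|\gk{\zeta',\Phi(\cS_{m,n}W)}|\lesssim r^{c'}e^{-c(n-m)}
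\]
for some constants $c,c'>0$.
\end{lemma}

\begin{proof}
Let $m<j\le n$, $K=L^{j-m}$ and $\zeta=S_{m,j}W(0)$. By Lemma \ref{lem:lin},
\[
\cS_{m,n}W=\cS_{j,n}\zeta+O(2^{j-n}).
\]
At a cost of $r^{O(1)}2^{j-n}$, we may therefore replace $\Phi(\cS_{m,n}W)$ by $\Psi(\zeta)=\Phi(\cS_{j,n}\zeta)$, viewed at scale $j$. The range and the coefficients of $\Psi$ are bounded by $\bar r=(rL^{n-j})^{O(1)}$. By \eqref{eq:shift}, $\Psi$ is unchanged by adding constants. Evaluating $\Psi$ at the origin, we have
\[
\gk{\zeta',\Psi(\zeta)}=K^{-2}\int\E\big[\zeta'(y)\otimes\Psi(\zeta)\big]\,dy ,
\]
where $y$ is at scale $m$ and ranges over a set of volume $O(\bar r^4K^4)$.

Fix $y$. Let $\zeta_1$ and $\zeta_2$ be obtained from $\zeta$ by deleting the contribution of $W(0)$ on $B(y,3)$ and on $B(y,6)$, respectively. Both differ from $\zeta$ by $O(K^{-2})$. The field $\zeta_1$ is independent of $\zeta'(y)$, and $\zeta_2$ is independent of the pair $(\zeta'(y),\zeta-\zeta_1)$. Expand $\Psi$ around $\zeta_1$, replace $\zeta_1$ by $\zeta_2$ in the derivative, factorise the expectation, and then replace $\zeta_2$ by $\zeta$. This gives
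\[
\E\big[\zeta'(y)\otimes\Psi(\zeta)\big]=\big(\E D\Psi(\zeta)\big)\big[\E(\zeta'(y)\otimes\zeta)\big]+O\big(\bar r^{O(1)}K^{-4}\big).
\]
By stationarity, $\int\E(\zeta'(y)\otimes\zeta(z))\,dy$ does not depend on $z$. So the first term integrates to zero, and $|\gk{\zeta',\Psi(\zeta)}|\lesssim\bar r^{O(1)}K^{-2}$. Now take $n-j$ to be a small fixed fraction of $n-m$.
\end{proof}

\begin{lemma}\label{lem:decor}
If $k^2\le n-m\le2\ell$, then $\gk{\xi_m,U_n(0)}=\tilde O(\lambda^5)$.
\end{lemma}

\begin{proof}
Put $\bar W_j=\cS_{m,j}W_m$ and $\bar U_j=\cN_2(\bar W_j)-\Loc\cN_2(\bar W_j)$. By Lemma \ref{lem:lin}(3) and \eqref{eq:taylor}, we have $W_j=\bar W_j+\tilde O(\lambda^2)$ and $U_j=\bar U_j+\tilde O(\lambda^3)$. Let $l=n-k$. Insert $W_n=\cS_{l,n}W_l+\sum_{j=l}^{n-1}\cS_{j+1,n}U_j$ into \eqref{eq:taylor}. With $\cN_2$ polarised and everything evaluated at $A=0$, we get
\[
U_n=\cN_2(\cS_{l,n}W_l)+\Big[2\cN_2\Big(\bar W_n,\sum_{j=l}^{n-1}\cS_{j+1,n}\bar U_j\Big)+\cN_3(\bar W_n)\Big]+\tilde O(\lambda^4).
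\]
For the first term, apply Lemma \ref{lem:stein} from scale $l$ to scale $n$, with $\zeta'=S_{m,l}\xi_m\equiv\xi_m$. This gives $O(e^{-ck})$. The bracket is a polynomial of degree three in $\bar W_l=\cS_{m,l}W_m$, with range and coefficients $L^{O(k)}$. It is unchanged by adding constants, by \eqref{eq:shift}. Lemma \ref{lem:stein} from scale $m$ to scale $l$ gives $L^{O(k)}e^{-c(k^2-k)}$. Both bounds are smaller than any power of $\lambda$, and the remainder contributes $\tilde O(\lambda^5)$.
\end{proof}

\subsection{One block of scales}

\begin{lemma}\label{lem:block}
There are maps $\mathsf b(\theta,C)$ and $\mathsf b'(\theta,C)$, smooth in $\theta\in\mathcal U$ and respectively linear and quadratic in $C$, such that for $n\ge\ell$ and $K=L^\ell$,
\begin{align*}
\theta_{n+\ell}-\theta_n&=\frac{\log K}{4\pi}\,\mathsf b(\theta_n,\cC_n)+O(\lambda^2),\\
\cC_{n+\ell}-\cC_n&=\frac{\log K}{4\pi}\,\mathsf b'(\theta_n,\cC_n)+O(k^4\lambda^4).
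\end{align*}
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a single quadratic expression.} Freeze $\theta=\theta_n$ in all operators. By Lemma \ref{lem:lin} and \eqref{eq:taylor},
\[
W_{n+j}=\cS^j\xi_n+O(2^{-j}\lambda)+\tilde O(\lambda^2),\qquad0\le j\le\ell .
\]
Put $Y=\sum_{j=1}^\ell\cD^{\ell-j}\cN_2(\cS^{j-1}\xi_n)$. Summing the errors gives
\begin{align}\label{eq:Y}
\cL_{\theta_{n+\ell}}-\cL_{\theta_n}=-\Loc Y+O(\lambda^2),\qquad\xi_{n+\ell}-\xi_n\equiv Y(0)+O(\lambda^2),
\end{align}
where the last error is measured in the seminorm of $\gk{\cdot,\cdot}$.

We work at scale $n+\ell$. Let $\zeta=\cD^\ell\xi_n$, which has range $1/K$. Let $\Gamma_j=L^{2(\ell-j)}\Gamma(L^{\ell-j}\cdot)$, and define
\[
F_0=\zeta,\qquad w_j=\Gamma_j*F_{j-1},\qquad F_j=F_{j-1}-\cL'_Aw_j,\qquad w=\sum_{j=1}^\ell w_j .
\]
Then $F_j=\cD^{\ell-j}\cS^j\xi_n$ and $\cL'_Aw=\zeta-F_\ell$. Compose $\cL_\theta-\kappa\zeta$ successively with the maps $A\mapsto A^{\kappa w_j(A)}$, $j=1,\dots,\ell$. By \eqref{eq:step}, the result is $\cL_\theta-\kappa F_\ell-\kappa^2Y+O(\kappa^3)$. On the other hand, the composite map is a single gauge transformation, with generator $\kappa w+O(\kappa^2)$. Define
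\[
\cM_A(y)=\tfrac12\,\partial_\kappa^2\,\cL_\theta\big(A^{\kappa y-\frac12\kappa^2Z^{-1}Q(y,y)}\big)\big|_{\kappa=0}.
\]
Comparing coefficients of $\kappa^2$ gives $-Y=\cM_A(w)+\cL'_Aw'$ for some functional $w'$. By \eqref{eq:locnull}, and since derivatives are null,
\[
-\Loc Y=\Loc\cM_A(w),\qquad Y(0)\equiv-\cM_0(w).
\]

\emph{Step 2: the mean.} Take $A$ affine, replace it by $\sigma_\tau A$, and compute modulo $\tau^3$. Then $\cL'_A=\cL'_0+\tau\cL^1+\tau^2\cL^2$. The operator $\cL^1$ is a constant combination of the $\partial_i$, and $\cL^2$ is a constant combination of the identity and the $x^j\partial_i$. Duhamel's formula gives a causal inverse $P_A=P+\tau P^1+\tau^2P^2$. The kernel $\partial_z^\mu P^j(0,z')$ is homogeneous in $z'$ of degree $j-2-|\mu|$, where $|\mu|$ is the parabolic order of the derivative. It is smooth for $z'\ne0$, and smooth in $\theta$.

The field $F_\ell$ is the integral of $\zeta$ against a kernel that is smooth, uniformly in $\ell$. Indeed, each of its terms is a convolution product as in Lemma \ref{lem:lin}(1), with at most two factors replaced by $\cL^1\Gamma_j$ or $\cL^2\Gamma_j$. The kernels $\Gamma_j$ and $\partial_i\Gamma_j$ have the summable $L^1$ norms $O(L^{j-\ell})$, and one of the three coarsest factors is unchanged. A factor $x$ is moved to the left by $\varrho*(xf)=x(\varrho*f)-(x\varrho)*f$. So the same Fourier bound applies.

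Near the origin, $w$ depends only on $\zeta$ in $B(0,1)$. We may thus multiply $\zeta$ by a fixed cutoff $\chi$. Inverting $\cL'_A$ then gives
\begin{align}\label{eq:w}
w=P_A(\chi\zeta)-w_\sharp ,
\end{align}
where $w_\sharp$ is the integral of $\zeta$ against a uniformly smooth kernel. The covariance of $\zeta$ with $w_\sharp$ is a smooth function of size $O(\lambda^2)$. So the terms of $\E\cM_A(w)(0)$ that contain $w_\sharp$ are $O(\lambda^2)$.

The $\tau^2$ coefficient of what remains is a finite sum of integrals
\[
\iint(\chi h)(z)\,\operatorname{Cov}\big(\zeta(z),\zeta(z')\big)\,(\chi h')(z')\,dz\,dz',
\]
where $h,h'$ are homogeneous kernels whose degrees add up to $-4$. The region $|z|\lesssim1/K$, cut out smoothly, contributes $O(\lambda^2)$, by scaling and the Schauder estimate. Elsewhere the integral over $z'$ is $(\chi h)(z)\,\cC_n\,(\chi h')(z)+O(\lambda^2K^{-1}|z|^{-5})$. The integral of a function of degree $-4$ over $K^{-1}\le|z|\le1$ is proportional to $\log K$. This proves the first formula. Explicitly, $\frac{\log K}{4\pi}\cL_{\mathsf b(\theta,C)}(A)(0)$ is the $\tau^2$ coefficient of
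\begin{align}\label{eq:b}
\int_{K^{-2}\le-t'\le1}C^{ab}\,\cM_A\big(P_A(\cdot,z')e_a,P_A(\cdot,z')e_b\big)(0)\,dz' .
\end{align}

\emph{Step 3: the variance.} For $A=0$, the field $w$ is the convolution of $\zeta$ with a kernel supported in $B(0,1)$, which differs from $P$ by a uniformly smooth function. Each term of $\cM_0(w)$ is bilinear in $w$ and has total parabolic order two. Since translations act trivially modulo null fields,
\[
-\cM_0(w)\equiv\int_{|y|\le2}\Xi(y)\big(\zeta(\cdot-y),\zeta(\cdot)\big)\,dy,\qquad\Xi=\Xi_0+O(1).
\]
Here $\Xi_0$ is the corresponding correlation integral of derivatives of $P$. That integral converges at infinity, where its integrand has degree $-6$. Thus $\Xi_0$ is homogeneous of degree $-2$, smooth away from the origin, and smooth in $\theta$.

The region $|y|\le10/K$ gives a field of seminorm $O(\lambda^2)$, by scaling. If $|y|,|y'|\ge10/K$, then by finite range the expectation of $\zeta(z-y)\otimes\zeta(z)\otimes\zeta(z'-y')\otimes\zeta(z')$ is exactly the sum of the two cross pairings. As in Step 2, we may replace each covariance by $\cC_n$ times a Dirac mass, at a cost of $O(\lambda^4)$. What is left is
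\begin{align}\label{eq:bprime}
\int_{K^{-1}\le|y|\le1}\Xi_0(y)(e_a,e_b)\otimes\big(\Xi_0(y)(e_c,e_d)+\Xi_0(-y)(e_d,e_c)\big)\,\cC_n^{ac}\cC_n^{bd}\,dy ,
\end{align}
which defines $\frac{\log K}{4\pi}\mathsf b'(\theta,\cC_n)$. By \eqref{eq:Y} and the Cauchy--Schwarz inequality, it equals $\gk{\xi_{n+\ell}-\xi_n,\xi_{n+\ell}-\xi_n}$ up to $O(\sqrt\ell\,\lambda^4)$.

It remains to bound the cross terms $\gk{\xi_n,U_j(0)}$ for $n\le j<n+\ell$. If $j\ge n+k^2$, Lemma \ref{lem:decor} gives $\tilde O(\lambda^5)$. For the other $k^2$ values of $j$, write $\xi_n\equiv\xi_{n-k^2}+O(k^2\lambda^2)$ and apply the same lemma to $\xi_{n-k^2}$. The total is $O(k^4\lambda^4)$.
\end{proof}

\subsection{The geometric form of the flow}

\begin{lemma}\label{lem:geom}
The ODE $\partial_s\theta=\mathsf b(\theta,C)$, $\partial_sC=\mathsf b'(\theta,C)$ preserves the relation $Z=\nu$. When it holds, the pair $(Z^{-1}Q,\,Z^{-1}CZ^{-\top})$ solves \eqref{eq:flow}.
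\end{lemma}

\begin{proof}
Formulas \eqref{eq:b} and \eqref{eq:bprime} are equivariant under multiplication of the equation by a constant matrix. So we may evaluate them at $Z=\nu=1$. We may also assume that $A$ agrees at the origin, up to weight two, with $g^{-1}\partial g$ for a map $g$, because such jets determine $\cL_{\mathsf b}$. Then $\cL=\cL_\theta(A)$ represents $\partial_tg-\nabla_i\partial_ig$, and the variation in the definition of $\cM_A(y)$ is geodesic to second order.

Along a geodesic variation we have $\nabla_\kappa y=0$, $\nabla_\kappa\partial_\mu g=\nabla_\mu y$ and $[\nabla_\kappa,\nabla_\mu]=R(y,\partial_\mu g)$. These rules and the first Bianchi identity give
\[
\nabla_\kappa^2\cL=R(y,\cL)y-(\nabla_yR)(y,A_i)A_i-(\nabla_{A_i}R)(y,A_i)y-4R(y,A_i)\nabla_iy .
\]
In the left-invariant frame, $\nabla_\kappa=\partial_\kappa+\Lambda_y$ and $\partial_\kappa y=-\Lambda_yy$. Hence
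\begin{align}\label{eq:M}
2\cM_A(y)=\nabla_\kappa^2\cL-2\Lambda_y\cL'_Ay-(\Lambda_y^2-\Lambda_{\Lambda_yy})\cL .
\end{align}

Insert $y_a=P_A(\cdot,z')e_a$, for which $\cL'_Ay_a=0$. Every remaining coefficient in \eqref{eq:M} has weight two, except that of $y\otimes\nabla_iy$, which has weight one. Since $\cL^1=-2\Lambda_{A_i}\partial_i$, we have, up to weight one,
\[
y_a=P(z-z')\,\Pi e_a,\qquad\nabla_iy_a=\partial_iP(z-z')\,\Pi e_a,\qquad\Pi=1-(x-x')^j\Lambda_{A_j}.
\]
Moreover, $\int P(t,x)^2dx=1/(8\pi t)$. So the integral in \eqref{eq:b} replaces $y\otimes y$ by $\frac{\log K}{4\pi}C$. After an integration by parts in $x'$, it replaces $y\otimes\nabla_iy$ by $\frac{\log K}{4\pi}\cdot\frac12\nabla_{A_i}C$. Recall that $C^{ab}\Lambda_{e_a}e_b=0$. We obtain
\[
\cL_{\mathsf b}(A)=\mathsf z\,\cL-\dot Q(A_i,A_i),\qquad\mathsf z=-\tfrac12\big(\mathcal R+C^{ab}\Lambda_{e_a}\Lambda_{e_b}\big),
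\]
where $\dot Q$ is the right side of the first equation in \eqref{eq:flow}. Thus $\partial_sZ=\partial_s\nu=\mathsf z$ and $\partial_s(Z^{-1}Q)=\dot Q$.

At $A=0$, formula \eqref{eq:M} reads $-\cM_0(y)=\Lambda_y\cL'_0y$. Hence $\Xi_0(y)(e_a,e_b)=P(y)\Lambda_{e_a}e_b$. Since $P(y)P(-y)=0$, formula \eqref{eq:bprime} gives $\mathsf b'=C^{ab}\Lambda_{e_a}C\Lambda_{e_b}^\top$. Therefore
\[
\partial_s(Z^{-1}CZ^{-\top})=C^{ab}\Lambda_{e_a}C\Lambda_{e_b}^\top-\mathsf zC-C\mathsf z^\top .
\]
This is the second equation in \eqref{eq:flow}, because $\nabla_XC=\Lambda_XC+C\Lambda_X^\top$.
\end{proof}

Put $s_n=n\lambda^2\log L/(4\pi)$. Choose $\beta_1>0$ so that the solution of the ODE in Lemma \ref{lem:geom}, started at $(\theta_0,C)$, stays in the interior of $\mathcal U\times\{|\cdot|\le|C|+1\}$ for $s\le2\beta_1$. By that lemma, the solution has the form
\[
\Theta(s)=\big((Z_s,Z_s,Z_sQ_s),\ Z_sC_sZ_s^\top\big).
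\]

\begin{proposition}\label{prop:flow}
For small $\lambda$, condition \eqref{eq:hyp} holds as long as $s_j\le2\beta_1$. Moreover, $(\theta_n,\lambda^{-2}\cC_n)-\Theta(s_n)\to0$ as $\lambda\to0$, uniformly in this range.
\end{proposition}

\begin{proof}
By \eqref{eq:taylor}, the pair $(\theta_n,\lambda^{-2}\cC_n)$ moves by $\tilde O(\lambda)$ within a block. So if it is close to $\Theta$ at the start of a block, then \eqref{eq:hyp} holds throughout that block. From the second block on, Lemma \ref{lem:block} says that the pair follows the Euler scheme for $\Theta$, with step $s_\ell$ and an error $O(s_\ell/k)$ per step. Induction over the blocks and the discrete Gronwall inequality give a total error of $O(1/k)$.
\end{proof}

\section{From the effective equations to the solution}\label{sec:proof}

We now prove Theorem \ref{thm:main}. Fix a small $r>0$, and let $N$ be given by $r/L<\eps L^N\le r$. Then $s_N\to\beta$. In the original units, all functionals at scales $n\le N$ have range at most $r$. They are therefore defined for the periodic noise, and have the same local laws as before. We use their versions on $\mathbb H$. A point, or a group-valued map, is denoted by the same symbol at all scales.

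\subsection{Existence}

Apply Propositions \ref{prop:bound} and \ref{prop:flow}, and Markov's inequality with $p$ a small multiple of $\lambda^{-2}$. The probability that $|W_n|_z>\eta$ somewhere in a given unit ball is $O(e^{-c/\lambda^2})$, where $c$ does not depend on $\beta\le\beta_1$. In total, $O(\eps^{-4})$ balls cover the times up to $T+1$ at all scales $n\le N$. Since $e^{-c/\lambda^2}=\eps^{c/(4\pi\beta)}$, we can fix $\beta_0\le\beta_1$ so that, with probability $1-O(\eps)$, all cutoffs $\chi_n$ equal one in this region. We then call the noise \emph{good}.

We have $\theta_N\to(Z_\beta,Z_\beta,Z_\beta Q_\beta)$. By the implicit function theorem and the Schauder estimates, $\cL_{\theta_N}=0$ has a deterministic solution $\bar g_\eps$ on $[0,T]$ with initial value $g_0$, and $\bar g_\eps\to\bar g$ in $C^{2+\alpha}$. Let $\bar A$ be its form at scale $N$. We extend all forms constantly in time after $T$. Then $\|\bar A\|=O(r)$, which is less than $\delta/4$ for small $r$.

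Next we solve
\[
\cL_{\theta_N}(\bar A^y)=W_N(\bar A^y),\qquad y(0)=0 .
\]
At scale $N$ the domain has bounded size, and $W_N$ and its derivative are $O(\lambda)$ on it. The contraction principle gives, with probability tending to one, a solution with $\bar A^y\in\cB_{\delta/2}$ and
\begin{align}\label{eq:y}
y=(\cL'_{\bar A})^{-1}W_N(\bar A)+O_{\mathbb P}(\lambda^2)\quad\text{in }C^{2+\alpha}.
\end{align}
Here $O_{\mathbb P}$ denotes a bound in probability. On the exceptional event, put $y=0$.

Define $\mathcal T_nA=\sigma_{1/L}(A^{v_n(A)})$. This map is holomorphic from $\cB_\delta$ to $\cB_{2\delta/L}$. By Cauchy's estimate, it is $\frac12$-Lipschitz on $\cB_{\delta/2}$. Put
\[
A^{[N]}=\bar A^y,\qquad A^{[n]}=\mathcal T_nA^{[n+1]},\qquad V_n=v_n(A^{[n+1]}).
\]
Then $A^{[0]}$ is the form of the map
\begin{align}\label{eq:product}
g^\eps=\bar g_\eps\,e^y\,e^{V_{N-1}}\cdots e^{V_0}.
\end{align}
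If the noise is good and $y$ solves its equation, \eqref{eq:exact} shows that $g^\eps$ solves \eqref{eq:spde}. The initial value is $g_0$, since all $V_n$ vanish at $t=0$. A solution in $C^{2+\alpha}$ is smooth and unique. This proves part (1).

We record one more estimate. The local $C^{2+\alpha}$ norm of $v_n(A)$ is bounded by the local size of $W_n$, uniformly in $A$. By telescoping, $\mathcal T_{n+1}\cdots\mathcal T_{j-1}A$ is locally $\sigma_{L^{n+1-j}}A+O(\lambda)$. Hence, by \eqref{eq:cauchy}, for $A\in\cB_{\delta/2}$,
\begin{align}\label{eq:V}
v_n(\mathcal T_{n+1}\cdots\mathcal T_{j-1}A)=\Gamma*\cD W_n(\sigma_{L^{n+1-j}}A)+O(\lambda^2).
\end{align}

\subsection{Pointwise statistics}

Suppose that there are $\mathsf n$ points. In this subsection, $V_n$ stands for $(V_n(z_j^\eps))_j\in\g^{\mathsf n}$.

\begin{lemma}\label{lem:decouple}
For $n\le N-2k$ there are $\tilde V_n\in\g^{\mathsf n}$ with the following properties.
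\begin{enumerate}
\item Their joint law is $\Sigma$-invariant, and $|\tilde V_n|\le k\lambda$.
\item For each $m$, the families $(\tilde V_n)_{n\le m}$ and $(\tilde V_n)_{n\ge m+3k}$ are independent.
\item $|V_n-\tilde V_n|\lesssim2^{-k}$ for all $n$, outside an event whose probability is smaller than any power of $\lambda$.
\item $\tilde V_n=\big((\Gamma*\cD\xi_n)(z_j^\eps)\big)_j+O(\lambda^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We modify $V_n$ three times. First, replace $A^{[n+k]}$ by $0$. As the maps $\mathcal T_j$ are contractions, this changes $V_n$ by $O(2^{-k})$. The result depends only on the noise within distance $O(\eps L^{n+k})$ of the points, and it satisfies (4) by \eqref{eq:V}.

Second, if $n\ge k$, replace the noise within distance $\eps L^{n-k}$ of the points by an independent copy. Use a new copy for each $n$, and treat one point at a time. Suppose that the noises before and after one replacement are both good. Let $W_j$ and $W'_j$ be the two sequences, and put $d_j=\sup_z|W_j-W'_j|_z$. For $j\ge n-k$ the difference is supported in a ball of radius $2$, and on such functions $\rho*\cD$ has norm $O(L^{-2})$. Hence
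\[
d_{j+1}\le\big(O(L^{-2})+O_L(\delta)+O_{L,\delta}(\eta)\big)\,d_j\le\tfrac12d_j ,
\]
where we include the last inequality among the requirements on $L,\delta,\eta$. So $d_j\lesssim2^{-k}$ for $j\ge n$, and $V_n$ again changes by $O(2^{-k})$.

Third, replace the result by $0$ if its norm exceeds $k\lambda$. By Proposition \ref{prop:bound}, this has probability $O(e^{-ck^2})$. All three operations commute with $\Sigma$, and the two families in (2) depend on disjoint parts of the noises.
\end{proof}

Let $N'$ be the largest multiple of $\ell$ below $N-2k$. The factor $e^y$ and the factors with $n\ge N'$ in \eqref{eq:product} together tend to the identity in probability. It therefore suffices to find the limit of $Y_0$, where $Y_n=e^{V_{N'-1}}\cdots e^{V_n}\in G^{\mathsf n}$. Define $\tilde Y_n$ in the same way from the $\tilde V_n$.

Let $n$ be a multiple of $\ell$, and put $V=\sum_{n\le j<n+\ell}\tilde V_j$. Let $F$ be a function on $G^{\mathsf n}$ whose left-invariant derivatives up to order three are $O(\omega)$, where $\omega(x)=1$ or $\omega(x)=|\Ad x|^2$. Taylor expansion gives
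\[
F(\tilde Y_n)-F(\tilde Y_{n+\ell})=\Big(V+\tfrac12V^2+\tfrac12\sum_{j>l}[\tilde V_j,\tilde V_l]\Big)F(\tilde Y_{n+\ell})+\tilde O(\lambda^3)\,\omega(\tilde Y_{n+\ell}).
\]
In the linear term, the summands with $j\le n+\ell-3k$ are independent of $\tilde Y_{n+\ell}$. In all other terms we replace $\tilde Y_{n+\ell}$ by $\tilde Y_{n+\ell+3k}$, or by $1$ for the top block. This costs $O(k^4\lambda^2)\omega$. The $\tilde V_j$ and their brackets have mean zero, by Assumption \ref{ass}. With $(e_a)$ now a basis of $\g^{\mathsf n}$, we get
\begin{align}\label{eq:gen}
\E F(\tilde Y_n)-\E F(\tilde Y_{n+\ell})=\tfrac12\E[V^aV^b]\,\E\big[e_ae_bF(\tilde Y_{n+\ell})\big]+O(k^4\lambda^2)\,\E\omega(\tilde Y_{n+\ell}).
\end{align}

By Lemma \ref{lem:decouple}(4), $V=(w(z_j^\eps))_j+\tilde O(\lambda^2)$, where $w$ is the field from the proof of Lemma \ref{lem:block} at $A=0$. The computation following \eqref{eq:w}, together with Proposition \ref{prop:flow}, gives
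\[
\E[w(z)\otimes w(z)]=s_\ell\big(C_{s_n}+o(1)\big).
\]
If $|z-z'|\ge2\eps L^{n+\ell}$, then $w(z)$ and $w(z')$ are independent. If $|z-z'|\le\eps L^n$, then $w_j(z)-w_j(z')=O(L^{-j}\lambda)$, so $w(z)-w(z')=O(\lambda)$. Thus $\E|V|^2=O(s_\ell)$ for all blocks. For all but a vanishing fraction of them, the operator in \eqref{eq:gen} is $s_\ell(\mathcal G_{s_n}+o(1))$, where
\[
\mathcal G_s=\tfrac12\sum_{j,l}\mathbf 1_{\{s>\beta a_{jl}\}}\,C_s^{ab}\,e_a^{(j)}e_b^{(l)} .
\]
This is the generator of $\mathbf B=(B^j)_j$.

For $F\in C_c^\infty(G^{\mathsf n})$, put $F_s(x)=\E F(x\mathbf B_s^{-1}\mathbf B_0)$, so that $\partial_sF_s=\mathcal G_sF_s$. The left-invariant derivatives of $F_s$ are bounded, because the adjoint action of the increments of $\mathbf B$ solves a linear SDE and has all moments. Apply \eqref{eq:gen} to $F_{s_n}$ and sum over the blocks. Since $k^4\lambda^2=o(s_\ell)$, we get $\E F(\tilde Y_0)\to\E F(\mathbf B_0)$.

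Finally, \eqref{eq:gen} with $F=\omega=|\Ad|^2$ gives $\E|\Ad\tilde Y_n|^2\lesssim1$. We also have
\begin{align}\label{eq:telescope}
Y_n\tilde Y_n^{-1}=Y_{n+1}\tilde Y_{n+1}^{-1}\exp\big(\Ad(\tilde Y_{n+1})\,O(|V_n-\tilde V_n|)\big).
\end{align}
As $N2^{-k}\to0$, it follows that $Y_0\tilde Y_0^{-1}\to1$ in probability. This proves part (4).

\subsection{Averages and their fluctuations}

We measure distances in the original units. Let $Y=e^{V_{N-2k-1}}\cdots e^{V_0}$, and let $\hat Y$ be the same product computed with $A^{[N-k]}=0$. This changes $V_n$ by $O(2^{n-N+k})$. For small $\eta$, the adjoint action of each factor has operator norm at most $3/2$. So the identity \eqref{eq:telescope} gives $Y\hat Y^{-1}=1+O(2^{-k})$. The field $\hat Y$ has range $O(rL^{-k})$ and is stationary on the support of $\phi$. By the previous subsection, $\hat Y(z)\to B_0$ in law.

Put $\mathsf D(z)[v]=\partial_\kappa f(\bar g_\eps e^{\kappa v}\hat Y)(z)|_{\kappa=0}$. This is a right-invariant derivative of $f$, so it is bounded, and $\E\mathsf D\to d(\mathsf Pf)(\bar g)$ uniformly. Put $\bar V_n=\Gamma*\cD W_n(\sigma_{L^{n+1-N}}\bar A)$. By \eqref{eq:product} and \eqref{eq:V},
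\[
\int\phi\,f(g^\eps)=\int\phi\,f(\bar g_\eps\hat Y)+\sum_{n=N-2k}^{N-1}\int\phi\,\mathsf D[\bar V_n]+\int\phi\,\mathsf D[y]+o_{\mathbb P}(\lambda).
\]

The first term has variance $O(L^{-4k})$, and its mean tends to $\int\phi\,\mathsf Pf(\bar g)$. All other terms tend to zero in probability. This proves part (2).

The integrand in the $n$-th summand is $O(\lambda)$ and has range $O(r\max(L^{n-N},L^{-k}))$. So the sum has standard deviation $O(r^2\lambda)$, with a constant independent of $r$.

In the third term, $y/\lambda$ is bounded in probability in $C^\alpha$, while $\mathsf D-\E\mathsf D$ is bounded and its range tends to zero. We may therefore replace $\mathsf D$ by $\E\mathsf D$, at a cost of $o_{\mathbb P}(\lambda)$. By \eqref{eq:y}, the term then equals the integral of the rescaled forcing $W_N(\bar A)$ against a deterministic function $\psi_\eps$, up to $o_{\mathbb P}(\lambda)$. This function solves the adjoint linearised equation with source $\phi\,\E\mathsf D$. It converges uniformly to the solution $\psi$ of the limiting adjoint equation.

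By \eqref{eq:cauchy}, $W_N(\bar A)-\xi_N=O(r\lambda)$. By Lemma \ref{lem:avg}(1), the contribution of this difference has standard deviation $O(r\lambda)$, again with a constant independent of $r$. Furthermore, $\xi_N=S_{N-k,N}\xi_{N-k}+\tilde O(\lambda^2)$. The field $\xi_{N-k}/\lambda$ has bounded moments, and its range in the original units tends to zero. By the central limit theorem for fields of finite range and Proposition \ref{prop:flow}, the contribution of $\xi_N/\lambda$ is asymptotically normal. Its variance tends to
\[
\int\langle\psi\otimes\psi,\ Z_\beta C_\beta Z_\beta^\top\rangle
\]
as first $\eps\to0$ and then $r\to0$.

The limiting linearised operator is $Z_\beta$ times $\nabla^\beta_t-\nabla^\beta_i\nabla^\beta_i-R^\beta(\cdot,\partial_i\bar g)\partial_i\bar g$. So the last display is the variance of $\int\phi\,d(\mathsf Pf)(J)$. Let $m_\eps$ be the sum of the means of the terms above, and let $r\to0$ slowly enough with $\eps$. This proves part (3), and completes the proof of Theorem \ref{thm:main}. \qed

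\end{document}
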